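\documentclass[reqno,a4paper]{amsart}
\usepackage{amssymb,amsmath,amsthm,mathtools,hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\N}{\mathbb N}
\newcommand{\E}{\mathbb E}
\newcommand{\Pb}{\mathbb P}
\newcommand{\Gs}{\mathcal G}
\newcommand{\Hs}{\mathcal H}
\newcommand{\Vs}{\mathcal V}
\newcommand{\Ws}{\mathcal W}
\newcommand{\1}{\mathbf 1}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\eps}{\varepsilon}

\title[Quorum trees]{General absorption terms: quorum trees and probabilistic solutions beyond superprocesses}
\author{Claude}
\date{Autonomous unpublished manuscript}

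\begin{document}

\begin{abstract}
For $1<p\le2$, the non-negative solutions of $\Delta u=u^p$ are described by the excursion measure of a superprocess. For $p>2$ there is no such process. We construct a substitute that exists for every $p>1$, and for a wide class of strictly convex absorption terms. It is a $\sigma$-finite measure on trees of Brownian particles in which children come in litters and each litter has a quorum. A particle wins if it reaches a target or if a quorum of one of its litters wins. The measure depends neither on the domain nor on the data. We show that the mass of the event that the root wins solves the Dirichlet problem. The non-negative solutions in an arbitrary open set are in bijection with the self-consistent assignments of winners that are decided at the boundary. Finally, maximal solutions are the winning masses of their singular sets. In particular, for every $p>1$, a compact set is removable if and only if it almost never wins. If all quorums equal one, we recover the classical hitting formulas.
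\end{abstract}

\maketitle

{\footnotesize
\noindent{\slshape\bfseries MSC 2020.} Primary: 60J68, 35J61. Secondary: 60J80, 60J45, 31C15.

\smallskip
\noindent{\slshape\bfseries Keywords.} semilinear elliptic equation, superprocess, voting model, recursive tree process, removable singularity, capacity.}

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

{\bf Absorption and branching.} We consider the equation
\begin{equation}\label{eq:pde}
\Delta u=\psi(u),\qquad u\ge0,
\end{equation}
in an open set $D\subset\R^d$, where $\psi$ is convex and increasing with $\psi(0)=0$. If $\psi''$ is completely monotone, then $\psi$ is the branching mechanism of a superprocess. Write $\mathbf n_x$ for its excursion measure, $X_D$ for its exit measure and $\mathcal R$ for its range. By the work of Dynkin \cite{Dy91,Dy02} (see also Le Gall \cite{LG99}), the functions
\begin{equation}\label{eq:dynkin}
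x\mapsto \mathbf n_x\big(1-e^{-\langle X_D,f\rangle}\big)\qquad\text{and}\qquad x\mapsto\mathbf n_x(\mathcal R\cap K\neq\emptyset)
\end{equation}
are, respectively, the solution with boundary values $f$ and, if $\psi$ grows fast enough, the largest solution outside the compact set $K$. The strength of these formulas is that one positive measure serves for all domains and all data. For $\psi(u)=u^p$ with $1<p\le 2$, they identify removable singularities with polar sets \cite{Dy91,LG95,DK96}. They also underlie the classification of all solutions in a smooth domain by Mselati \cite{Ms04} and Dynkin \cite{Dy04}. We refer to \cite{LG07} for a survey.

\smallskip

{\bf Beyond branching mechanisms.} The analytic theory has no barrier at $p=2$. Removable sets are characterised for all $p>1$ \cite{BP84,MV98,MV01}, and Marcus \cite{Ma12} extended the classification to all exponents. The probabilistic theory does have such a barrier. The first formula in \eqref{eq:dynkin} makes the solution with data $\theta f$ a Bernstein function of $\theta$. For $\psi(u)=u^p$ this solution behaves like $a\theta-b\theta^p$ as $\theta\to0$, with $b>0$, and no Bernstein function does so if $p>2$.

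\smallskip

Several approaches address this gap. Popier \cite{Po07} represents minimal blow-up solutions, for all $p>1$, by backward stochastic differential equations with singular terminal value. There one solves a nonlinear equation for each datum, and only boundary sets hit by the underlying diffusion are seen. Vilela Mendes \cite{VM12} proposes superprocesses with values in signed measures and distributions. Branching diffusions with multiplicative weights treat polynomial nonlinearities under integrability conditions that restrict the size of the data or of the domain \cite{AC20,PP21}. Voting models avoid signs. Etheridge, Freeman and Penington \cite{EFP17} represent the Allen--Cahn equation by majority voting on a branching Brownian motion. Expansions in the Bernstein basis turn any polynomial vanishing at $0$ and $1$ into a random voting rule; see Cordero, Hummel and Schertzer \cite{CHS22} and An, Henderson and Ryzhik \cite{AHR23}, and \cite{KLS24} for non-polynomial terms. These models describe solutions with values in $[0,1]$. Applied to \eqref{eq:pde}, they require a different tree for each a priori bound on $u$.

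\smallskip

As far as we know, no counterpart of $\mathbf n_x$ has been found for any $p>2$. We construct one and answer the following questions.
\begin{enumerate}
\item[(Q1)] Is there a positive measure, independent of domain and data, under which the solution of the Dirichlet problem is the mass of an event?
\item[(Q2)] Does the same measure describe all solutions, bounded or not?
\item[(Q3)] What replaces polar sets in the description of removable singularities?
\end{enumerate}

The construction is easiest to state for $\psi(u)=u^3$. Each particle performs a Brownian motion and carries a fixed level $\ell>0$. It dies at rate $3\ell^2$. It bears a single child with level in $\mathrm dt$ at rate $6\ell\dd t$, and twins with levels in $\mathrm dt_1\dd t_2$ at rate $6\dd t_1\dd t_2$, where $t>\ell$ and $t_2>t_1>\ell$. A particle \emph{wins} if it reaches $\partial D$ at a point where $f$ exceeds its level, or if one of its single children wins, or if both members of a pair of its twins win. We prove that
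\[
u(x)=\int_0^\infty \mathrm P_{x,\ell}(\text{the initial particle wins})\dd\ell
\]
solves $\Delta u=u^3$ with boundary values $f$. The twins are what a superprocess cannot provide. For a general $\psi$, children come in litters and each litter has a quorum.

\smallskip

The construction combines several known ideas. Writing a nonlinearity as a positive combination of voting probabilities is the technique of \cite{CHS22,AHR23}; we use Poisson instead of binomial samples. Particles that carry levels and give birth at higher levels appear in the Poisson representation of superprocesses by Kurtz and Rodrigues \cite{KR11}. The shifted functions $\psi(\lambda+\cdot)-\psi(\lambda)$, which govern the levels above $\lambda$, are familiar from the pruning of L\'evy trees \cite{AD12}. Our answer to (Q2) is phrased in terms of recursive tree processes in the sense of Aldous and Bandyopadhyay \cite{AB05}. The passage from bounded data to singular sets follows the scheme of \cite{Dy02,LG99}.

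\bigskip

{\bf Outline.} Section~\ref{s2} defines the tree and states the results. Section~\ref{s3} determines the absorption terms that can be treated. Sections~\ref{s4}, \ref{s5} and \ref{s6} contain the proofs for (Q1), (Q2) and (Q3), respectively.

\section{Summary of main results}\label{s2}

\textbf{Notation.} Under $\Pb_x$, the process $\xi$ is a Brownian motion in $\R^d$ with generator $\Delta$, started at $x$. For an open set $G$ we put $\tau_G\coloneqq\inf\{s\ge0:\xi_s\notin G\}$. We write $G\Subset D$ if $G$ is open with compact closure in $D$, and $B(x,\rho)$ for an open ball.

Throughout, $\psi$ is convex and not linear, of class $C^1$ on $[0,\infty)$ and $C^2$ on $(0,\infty)$, with $\psi(0)=0$ and $\psi'(0)\ge0$. For $\lambda\ge0$ set
\[
\psi_\lambda(v)\coloneqq\psi(\lambda+v)-\psi(\lambda),\qquad v\ge0.
\]
A \emph{$\lambda$-solution} is a non-negative $C^2$ function with $\Delta v=\psi_\lambda(v)$. A \emph{solution} is a $0$-solution.

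\subsection{Quorum decompositions}
The following notion replaces the L\'evy--Khintchine formula.

\begin{definition}[Quorum decomposition]
A \emph{quorum decomposition} of $\psi$ is a measurable family $(\Lambda_\ell)_{\ell>0}$ of measures on $\{1,2,\dots\}\times[0,\infty)$ such that
\begin{equation}\label{eq:decomp}
\psi''(\ell+v)=\int \frac{v^{k-1}}{(k-1)!}\,e^{-rv}\,\Lambda_\ell(\mathrm dk,\mathrm dr),\qquad \ell,v>0.
\end{equation}
We call the variable $k$ the \emph{quorum}.
\end{definition}

\begin{proposition}[Existence]\label{prop:decomp}\hfill
\begin{enumerate}
\item A quorum decomposition exists if and only if $\psi''>0$ on $(0,\infty)$ and $\liminf_{u\to\infty}u^{-1}\log\psi''(u)>-\infty$.
\item All quorums can be taken equal to $1$ if and only if $\psi''$ is completely monotone.
\item Let $\psi(u)=u^p$ with $p>1$. Put $m\coloneqq\lceil p\rceil-1$ and $\theta\coloneqq m+1-p\in[0,1)$. Let $\gamma_0\coloneqq\delta_0$, and $\gamma_\theta(\mathrm dr)\coloneqq r^{\theta-1}\dd r/\Gamma(\theta)$ if $\theta>0$. Then
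\[
\Lambda_\ell(\{k\}\times\mathrm dr)\coloneqq p(p-1)\frac{(m-1)!}{(m-k)!}\,\ell^{m-k}e^{-r\ell}\,\gamma_\theta(\mathrm dr),\qquad 1\le k\le m,
\]
defines a quorum decomposition. No decomposition uses only quorums smaller than $m$.
\end{enumerate}
\end{proposition}

Besides all powers, this covers for example $e^u-1$ and $u\log(1+u)$. From now on we fix $\psi$ together with a quorum decomposition. In particular, $\psi'(\ell)>0$ for $\ell>0$.

\subsection{The quorum tree}
A \emph{litter} is a pair $(k,\eta)$, where $k\ge1$ is its quorum and $\eta\subset(0,\infty)$ is a locally finite set of levels. For $r>0$, let $\mathsf m_\ell^{k,r}$ be $r^{-k}$ times the law of a Poisson process of intensity $r$ on $(\ell,\infty)$. Let $\mathsf m_\ell^{k,0}$ be Lebesgue measure on the $k$-point sets $\{t_1,\dots,t_k\}$ with $\ell<t_1<\dots<t_k$. Define the \emph{litter measure}
\[
\mathsf L_\ell\coloneqq\int\Lambda_\ell(\mathrm dk,\mathrm dr)\;\delta_k\otimes\mathsf m_\ell^{k,r}.
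\]
By \eqref{eq:rate} below, the litters whose $k$-th lowest level is at most $M$ have mass $\psi'(M)-\psi'(\ell)$, for $M>\ell$. Hence $\mathsf L_\ell$ is $\sigma$-finite.

\begin{definition}[Quorum tree]\label{def:tree}
The \emph{life} of an individual born at $y$ with level $\ell$ is built from three independent ingredients:
\begin{itemize}
\item a Brownian motion $\xi$ started at $y$;
\item an exponential lifetime of rate $\psi'(\ell)$;
\item a Poisson process of points $(s,k,\eta)$ with intensity $\mathrm ds\otimes\mathsf L_\ell$, of which we keep those that precede its death.
\end{itemize}
A point $(s,k,\eta)$ stands for a litter with quorum $k$. For each $t\in\eta$ it contains one child, born at $\xi_s$ with level $t$. Given their birthplaces and levels, the children and their descendants evolve independently by the same rules. Let $\mathrm P_{x,\ell}$ be the law of the resulting countable tree if the root is born at $x$ with level $\ell$, and set
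\[
\N_x\coloneqq\int_0^\infty\mathrm P_{x,\ell}\dd\ell .
\]
The tree \emph{stopped in $D$} is obtained by stopping each individual when it leaves $D$ and deleting its later litters with all their descendants.
\end{definition}

\begin{definition}[Winners]\label{def:win}
Suppose that some individuals of a stopped or unstopped tree are declared to \emph{score}. The set of \emph{winners} is the smallest set that contains all scorers, and contains every individual that has a litter with at least as many winners as its quorum.
\end{definition}

Quorums are finite, so every win is certified by finitely many individuals. Moreover, adding scorers or litters can only enlarge the set of winners.

\subsection{The Dirichlet problem}
Our first theorem answers (Q1).

\begin{theorem}[Dirichlet problem]\label{thm:dir}
Let $D$ be bounded and open, and let $f\ge0$ be a bounded Borel function on $\partial D$. In the tree stopped in $D$, let an individual score if it reaches $\partial D$ alive at a point where $f$ exceeds its level. Then $u(x)\coloneqq\N_x(\text{the root wins})$ is the unique non-negative solution of
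\[
u(x)+\E_x\int_0^{\tau_D}\psi(u(\xi_s))\dd s=\E_xf(\xi_{\tau_D}),\qquad x\in D.
\]
In particular, $u$ solves \eqref{eq:pde} in $D$, and it tends to $f(y)$ at every regular boundary point $y$ at which $f$ is continuous.
\end{theorem}

\begin{remark}[Other motions]
The proof of the integral equation uses only the Markov property and the bound $\sup_x\E_x\tau_D<\infty$. For space-time Brownian motion it represents the Cauchy problem for $\partial_tu=\Delta u-\psi(u)$.
\end{remark}

\subsection{Elections and general solutions}
A general solution has no boundary function. We therefore drop the scorers and ask for self-consistent assignments of winners.

\begin{definition}[Election]\label{def:election}
Let $D$ be open. An \emph{election} in $D$ is a measurable family $(\mathbf P_{x,\ell})_{x\in D,\,\ell>0}$ of laws of trees stopped in $D$, in which every individual is labelled as elected or not. A litter is \emph{successful} if its number of elected members is at least its quorum. We require the following.
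\begin{enumerate}
\item[(E1)] Under $\mathbf P_{x,\ell}$ the life of the root is as in Definition~\ref{def:tree}. Given this life, the labelled subtrees of its children are independent, and that of a child born at $y$ with level $t$ has law $\mathbf P_{y,t}$.
\item[(E2)] Almost surely, the root is elected if and only if it has a successful litter.
\item[(E3)] With $\mathbf N_x\coloneqq\int_0^\infty\mathbf P_{x,\ell}\dd\ell$, the \emph{mass} $u(x)\coloneqq\mathbf N_x(\text{the root is elected})$ is locally bounded in $D$.
\end{enumerate}
For $G\Subset D$, the \emph{$G$-game} is played on the tree stopped in $G$. An individual scores if it reaches $\partial G$ alive and has a successful litter afterwards. The election is \emph{decided at the boundary} if, for all $G\Subset D$ and $x\in G$, $\mathbf N_x$-almost every elected root wins the $G$-game.
\end{definition}

Forgetting the labels turns $\mathbf N_x$ into $\N_x$, stopped in $D$. Thus all elections live on the same random tree, and the next result answers (Q2).

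\begin{theorem}[Representation of all solutions]\label{thm:all}
Assume that $\psi'(u)\to\infty$ as $u\to\infty$, and let $D\subset\R^d$ be any open set. The map that sends an election to its mass is a bijection from the elections in $D$ that are decided at the boundary onto the solutions of \eqref{eq:pde} in $D$. For the election with mass $u$ and for $\lambda\ge0$, the function
\[
x\mapsto\mathbf N_x(\text{the root is elected and its level exceeds }\lambda)
\]
is the largest $\lambda$-solution in $D$ dominated by $u$.
\end{theorem}

\subsection{Singular sets}
We now assume the Keller--Osserman condition
\begin{equation}\label{eq:KO}
\int_1^\infty\Big(\int_0^s\psi(t)\dd t\Big)^{-1/2}\dd s<\infty ,
\end{equation}
which holds for all powers $p>1$ and implies that $\psi'$ is unbounded. Let $D$ be an open set all of whose boundary points are regular for Brownian motion. The case $D=\R^d$ is allowed.

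\begin{definition}[Winning sets]
For a closed set $F\subset\R^d$, let $\Vs_D(F)$ be the event that the root wins in the tree stopped in $D$ if the scorers are the individuals whose trajectories meet $F$. For a compact set $K$ with closed $1/n$-neighbourhood $K^n$, and for an arbitrary set $B$, put
\[
\Ws_D(K)\coloneqq\bigcap_{n\ge1}\Vs_D(K^n),\qquad \Ws_D(B)\coloneqq\bigcup_{K\subset B\text{ compact}}\Ws_D(K).
\]
On the event $\Ws_D(B)$ we say that \emph{$B$ wins}.
\end{definition}

\begin{theorem}[Maximal solutions]\label{thm:max}
Assume \eqref{eq:KO}.
\begin{enumerate}
\item For compact $K\subset\R^d$, the function $U_K(x)\coloneqq\N_x(\Ws_D(K))$ is the largest solution in $D\setminus K$ that tends to $0$ at every point of $\partial D\setminus K$.
\item For a Borel set $B\subset\R^d$ and $x\in D\setminus B$, the event $\Ws_D(B)$ is measurable for the completion of $\N_x$, and
\[
\N_x(\Ws_D(B))=\sup\{U_K(x):K\subset B\text{ compact}\}.
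\]
\item In the election in $D\setminus K$ with mass $U_K$, almost everywhere, the root is elected if and only if $K$ wins.
\end{enumerate}
\end{theorem}

Together with the analytic characterisation of removable sets, this answers (Q3). Write $C_{\alpha,p'}$ for the Bessel capacity, where $p'\coloneqq p/(p-1)$.

\begin{corollary}[Removable sets]\label{cor:rem}
Let $\psi(u)=u^p$ with $p>1$.
\begin{enumerate}
\item A compact set $K\subset\R^d$ satisfies $\N_x(\Ws_{\R^d}(K))=0$ for all $x\notin K$ if and only if $C_{2,p'}(K)=0$.
\item Let $d\ge2$, let $D$ be a bounded $C^2$ domain and let $x\in D$. A Borel set $B\subset\partial D$ satisfies $\N_x(\Ws_D(B))=0$ if and only if $C_{2/p,p'}(B)=0$, where the capacity is taken in $\partial D$.
\end{enumerate}
\end{corollary}

\begin{remark}[Superprocesses]
If all quorums equal $1$, the root wins as soon as one individual scores. Then $K$ wins if and only if it meets the closure of the union of all trajectories. Theorem~\ref{thm:max}--(1) becomes the second formula in \eqref{eq:dynkin}, and Corollary~\ref{cor:rem} becomes the description of polar sets in \cite{Dy91,LG95,DK96}. With larger quorums, a union of two losing sets may win.
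\end{remark}

\subsection{Open questions}
\begin{enumerate}
\item Theorem~\ref{thm:all} represents all solutions, but it does not classify them by boundary traces. Can elections give a probabilistic proof of the classification in \cite{Ma12}?
\item By Theorem~\ref{thm:max}--(3), the election of a maximal solution is a function of the unlabelled tree. Which other solutions have this property?
\item Can the quorum tree be coded by a path-valued process, as super-Brownian motion is by the Brownian snake?
\end{enumerate}

\section{From absorption terms to quorum decompositions}\label{s3}

This section proves Proposition~\ref{prop:decomp}. The main step is a Poisson version of the peeling argument of Keane and O'Brien \cite{KO94} for Bernoulli factories.

\begin{lemma}\label{lem:peel}
Let $g$ be continuous on $[0,\infty)$ with $g(v)\ge ce^{-\rho v}$ for some $c,\rho>0$. Then $g(v)=\sum_{i\ge1} c_iv^{j_i}e^{-r_iv}$ for all $v\ge0$, with $c_i\ge0$, $r_i>0$ and integers $j_i\ge0$.
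\end{lemma}

\begin{proof}
Fix $L\ge1$. We claim that there is a finite sum $h$ of the stated form with $h\le\frac23g$ on $[0,\infty)$ and $h\ge\frac13g$ on $[0,L]$. Choose a continuous $\phi$ with $0\le\phi\le g/2$ that equals $g/2$ on $[0,L]$ and vanishes on $[L+1,\infty)$. Let $Z_a$ be Poisson with mean $a$, and put
\[
h_n(v)\coloneqq\E\,\phi(Z_{nv}/n)=\sum_{j\le n(L+1)}\phi(j/n)\frac{(nv)^j}{j!}e^{-nv}.
\]
By Chebyshev's inequality, $h_n\to\phi$ uniformly on $[0,2L+2]$. So $|h_n-\phi|\le g/6$ on this interval for large $n$. For $v\ge 2L+2$, the Chernoff bound gives
\[
h_n(v)\le\|\phi\|_\infty\Pb(Z_{nv}\le nv/2)\le\|\phi\|_\infty e^{-nv/8},
\]
which is at most $\frac23ce^{-\rho v}$ for all such $v$ if $n$ is large. This proves the claim.

The remainder $g-h$ is at least $g/3$, so it again satisfies the assumptions. It is at most $\frac23g$ on $[0,L]$. Applying the claim successively with $L=1,2,\dots$ gives remainders that tend to $0$ pointwise.
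\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:decomp}]
(1) Suppose that \eqref{eq:decomp} holds, and choose $u_0$ with $\psi''(u_0)>0$. For each $\ell<u_0$ the measure $\Lambda_\ell$ is non-zero, so it charges some set $\{k\}\times[0,\rho]$. Hence $\psi''(\ell+v)\ge cv^{k-1}e^{-\rho v}$ for some $c>0$ and all $v>0$. Both conditions follow.

Conversely, apply Lemma~\ref{lem:peel} to $\psi''(1/n+\cdot)$ for each $n\ge1$. Given $\ell>0$, put $n\coloneqq\lceil1/\ell\rceil$ and $a\coloneqq\ell-1/n\ge0$. The $n$-th expansion gives
\[
\psi''(\ell+v)=\sum_ic_ie^{-r_ia}(a+v)^{j_i}e^{-r_iv}.
\]
The binomial theorem turns this into \eqref{eq:decomp}, with weights that are measurable in $\ell$.

(2) This is Bernstein's theorem on completely monotone functions.

(3) We have $(\ell+v)^{p-2}=(\ell+v)^{m-1}\int e^{-r(\ell+v)}\gamma_\theta(\mathrm dr)$. Expanding the first factor gives \eqref{eq:decomp}. If all quorums of some decomposition are at most $j$, then \eqref{eq:decomp} yields $\psi''(1+v)\le v^{j-1}\psi''(2)$ for $v\ge1$. Thus $j\ge p-1$, that is, $j\ge m$.
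\end{proof}

\section{The Dirichlet problem}\label{s4}

We first recall some classical facts. We then compute the effect of one generation of the tree, and deduce a version of Theorem~\ref{thm:dir} with random scoring.

\subsection{Analytic preliminaries}
Let $G$ be bounded and open, and write $\tau=\tau_G$. Set
\[
\Gs a(x)\coloneqq\E_x\int_0^\tau a(\xi_s)\dd s,\qquad \Hs b(x)\coloneqq\E_xb(\xi_\tau).
\]
Let $V\ge0$, $a$ and $b$ be bounded Borel functions. The Feynman--Kac formula says that the unique bounded solution of $z+\Gs(Vz)=\Gs a+\Hs b$ is
\begin{equation}\label{eq:FK}
z(x)=\E_x\Big[\int_0^\tau e^{-\int_0^sV(\xi_t)\dd t}a(\xi_s)\dd s+e^{-\int_0^\tau V(\xi_t)\dd t}b(\xi_\tau)\Big].
\end{equation}
Taking for $V$ a difference quotient of $\psi_\lambda$ gives the comparison principle.
\begin{enumerate}
\item[(S1)] Let $z_1,z_2\ge0$ be bounded with $z_i+\Gs\psi_\lambda(z_i)=\Gs a_i+\Hs b_i$. If $a_1\le a_2$ and $b_1\le b_2$, then $z_1\le z_2$.
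\end{enumerate}
Hence, for bounded $b\ge0$, the equation $v+\Gs\psi_\lambda(v)=\Hs b$ has at most one non-negative solution. A solution exists; this is classical, and it also follows from Proposition~\ref{prop:dir}. We denote it by $S^\lambda_Gb$, extend it by $b$ to $\partial G$, and write $S_G\coloneqq S^0_G$. The function $\psi_\lambda$ is superadditive and increases with $\lambda$. So by (S1), $S_G^\lambda b$ is increasing and subadditive in $b$, and decreasing in $\lambda$.

The next facts follow from the strong Markov property, It\^o's formula and interior elliptic regularity; see \cite[Ch.~8]{Dy02}.
\begin{enumerate}
\item[(S2)] The function $v=S^\lambda_Gb$ is a $\lambda$-solution in $G$. It tends to $b$ at regular boundary points at which $b$ is continuous, and $v=S^\lambda_{G'}v$ in every open $G'\subset G$. Conversely, a $\lambda$-solution $v$ in $G$ that is continuous on $\overline G$ equals $S_G^\lambda v$.
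\end{enumerate}
By (S2) and dominated convergence, a locally bounded pointwise limit of $\lambda$-solutions is a $\lambda$-solution.

\subsection{One generation}
A \emph{profile} on an open set $D$ is a Borel function $q:D\times(0,\infty)\to[0,1]$ such that $\int_0^\infty q(\cdot,t)\dd t$ is locally bounded. With a profile we associate
\[
v_\ell(y)\coloneqq\int_\ell^\infty q(y,t)\dd t,\qquad w_\ell\coloneqq\ell+v_\ell,\qquad A^\ell_s\coloneqq\int_0^s\psi'(w_\ell(\xi_t))\dd t\quad(s\le\tau_D).
\]
The map $\ell\mapsto w_\ell(y)$ is non-decreasing and Lipschitz, with derivative $1-q(y,\ell)$ almost everywhere. Define
\begin{equation}\label{eq:R}
R_Dq(x,\ell)\coloneqq\E_x\int_0^{\tau_D}\big(\psi'(w_\ell(\xi_s))-\psi'(\ell)\big)e^{-A_s^\ell}\dd s.
\end{equation}
Note that $R_Dq$ depends on $q$ only through the functions $v_\ell$.

\begin{lemma}\label{lem:one}
Consider the root under $\mathrm P_{x,\ell}$, stopped in $D$. Given its life, mark its children independently, a child born at $y$ with level $t$ being marked with probability $q(y,t)$. Call a litter successful if its number of marked members is at least its quorum. Then the root has a successful litter with probability $R_Dq(x,\ell)$. Given its Brownian path, and on $\{\tau_D<\infty\}$, it reaches $\partial D$ alive without a successful litter with probability $\exp(-A^\ell_{\tau_D})$.
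\end{lemma}

\begin{proof}
Fix a birthplace $y$ and write $v=v_\ell(y)$. If $r>0$, the number of marked points of a Poisson process of intensity $r$ on $(\ell,\infty)$ is Poisson with mean $rv$. Hence success has $\mathsf m_\ell^{k,r}$-mass
\[
r^{-k}\,\Pb(Z_{rv}\ge k)=\int_0^v\frac{a^{k-1}}{(k-1)!}e^{-ra}\dd a .
\]
If $r=0$, all $k$ members must be marked. The mass is then $v^k/k!$, which is the same integral. By \eqref{eq:decomp}, the $\mathsf L_\ell$-mass of success is
\begin{equation}\label{eq:rate}
\int_0^v\psi''(\ell+a)\dd a=\psi'(w_\ell(y))-\psi'(\ell).
\end{equation}
By the marking theorem, given $\xi$, the successful litters form a Poisson process with rate $\psi'(w_\ell(\xi_s))-\psi'(\ell)$. Death occurs independently at rate $\psi'(\ell)$. So the first of these events occurs at rate $\psi'(w_\ell(\xi_s))$, and both statements follow.
\end{proof}

\subsection{Integration over the levels}

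\begin{proposition}\label{prop:dir}
Let $G$ be bounded and open. Let $g:\partial G\times(0,\infty)\to[0,1]$ be Borel, put $b_\lambda\coloneqq\int_\lambda^\infty g(\cdot,t)\dd t$, and assume that $b_0$ is bounded. In the tree stopped in $G$, let an individual of level $\ell$ that reaches $\partial G$ alive at $y$ score with probability $g(y,\ell)$, independently of everything else. Let $q(x,\ell)$ be the probability that the root wins. Then
\[
\int_\lambda^\infty q(\cdot,t)\dd t=S^\lambda_Gb_\lambda,\qquad\lambda\ge0.
\]
\end{proposition}

\begin{proof}
Assume first that $g(\cdot,t)=0$ for $t\ge M$. Children have higher levels than their parents, so no individual of level at least $M$ wins. Hence $q$ is a profile with $v_M=0$, and $w_\ell\le M$ for $\ell\le M$. The claim is trivial for $\lambda\ge M$.

Let $W_0\coloneqq\emptyset$. Let $W_{n+1}$ consist of the scorers and of the individuals that have a litter with a quorum of members in $W_n$. The sets $W_n$ increase to the set of winners. Thus $q_n(x,\ell)\coloneqq\mathrm P_{x,\ell}(\text{root}\in W_n)$ increases to $q(x,\ell)$. Given the life of the root, its children belong to $W_n$ independently, with probabilities given by $q_n$. So Lemma~\ref{lem:one} expresses $q_{n+1}$ in terms of $q_n$. Letting $n\to\infty$, dominated convergence gives
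\[
q(x,\ell)=R_Gq(x,\ell)+\E_x\big[e^{-A^\ell_\tau}g(\xi_\tau,\ell)\big],\qquad 0<\ell<M.
\]
This is \eqref{eq:FK} with $V=\psi'(w_\ell)$ and $a=\psi'(w_\ell)-\psi'(\ell)$. Therefore
\begin{equation}\label{eq:level}
q(\cdot,\ell)+\Gs\big[\psi'(\ell)-(1-q(\cdot,\ell))\,\psi'(w_\ell)\big]=\Hs g(\cdot,\ell).
\end{equation}
At each point of $G$ and for almost every $\ell$, the term in brackets is the derivative in $\ell$ of the Lipschitz function
\[
\psi(\ell)-\psi(w_\ell)=-\psi_\ell(v_\ell).
\]
This function vanishes at $\ell=M$. Integrating \eqref{eq:level} over $\ell\in(\lambda,M)$ and using Fubini's theorem, we obtain
\begin{equation}\label{eq:integrated}
v_\lambda+\Gs\psi_\lambda(v_\lambda)=\Hs b_\lambda .
\end{equation}

For general $g$, allow only the scorers of level less than $M$. A win uses finitely many scorers, so the winning probabilities increase to $q$ as $M\to\infty$. By monotone convergence, \eqref{eq:integrated} remains valid.
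\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:dir}]
Apply Proposition~\ref{prop:dir} with $G=D$, $g(y,t)=\1_{\{t<f(y)\}}$ and $\lambda=0$. The remaining statements follow from (S1) and (S2).
\end{proof}

\section{Elections and general solutions}\label{s5}

Here we prove Theorem~\ref{thm:all}. We reduce it to a fixed-point equation for profiles, and then solve that equation for each given solution $u$.

\subsection{Reduction to profiles}
The \emph{profile of an election} is $q(x,\ell)\coloneqq\mathbf P_{x,\ell}(\text{the root is elected})$. Its mass is then $v_0$.

\begin{lemma}\label{lem:rtp}
The elections in $D$ correspond bijectively to the profiles with $q=R_Dq$.
\end{lemma}

\begin{proof}
The profile of an election satisfies $q=R_Dq$ by (E1), (E2) and Lemma~\ref{lem:one}. Fix $n\ge0$. By (E1), given the lives in generations $0,\dots,n-1$, the individuals of generation $n$ are elected independently with probabilities given by $q$. By (E2), their labels determine those of all earlier generations. Hence $q$ determines the election.

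Conversely, let $q=R_Dq$. Use the same recipe to define a joint law for the lives in generations less than $n$ and the labels in generations at most $n$. In the law for $n+1$, Lemma~\ref{lem:one} shows that the individuals of generation $n$ are elected independently with probabilities $R_Dq=q$, given the earlier lives. So these laws are consistent, and Kolmogorov's theorem yields a law $\mathbf P_{x,\ell}$ of the whole labelled tree. Measurability in $(x,\ell)$, (E1) and (E2) hold at each finite depth, and hence in the limit.
\end{proof}

\begin{lemma}\label{lem:decided}
An election is decided at the boundary if and only if its mass is a solution. In that case, $v_\lambda$ is a $\lambda$-solution for every $\lambda\ge0$.
\end{lemma}

\begin{proof}
Fix $G\Subset D$, and condition on the life of the root up to $\tau_G$. Suppose that it reaches $\partial G$ alive at $y$. By the strong Markov property, the lack of memory of the lifetime and Lemma~\ref{lem:one}, it scores in the $G$-game with probability $R_Dq(y,\ell)=q(y,\ell)$. By (E1), this event is independent of the labelled subtrees of the children born before $\tau_G$. Iterating over the generations shows that the $G$-game has the law described in Proposition~\ref{prop:dir}, with $g=q$. Hence
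\[
\mathbf N_x(\text{the root wins the $G$-game and its level exceeds }\lambda)=S_G^\lambda v_\lambda(x).
\]
By (E2), every winner of the $G$-game is elected. Since $v_0(x)<\infty$, the election is therefore decided at the boundary if and only if $v_0=S_Gv_0$ for all $G\Subset D$. By (S2) this means that $v_0$ is a solution. In that case, winning and being elected agree almost everywhere, so $v_\lambda=S^\lambda_Gv_\lambda$ for all $\lambda$ and $G$.
\end{proof}

\subsection{Existence}
Let $u$ be a solution in $D$. Choose $G_1\Subset G_2\Subset\cdots$ with union $D$. Then $\tau_n\coloneqq\tau_{G_n}$ increases to $\tau_D$. For $\lambda\ge0$ we have $S^\lambda_{G_n}u\le S_{G_n}u=u$. By (S1) and (S2), $S^\lambda_{G_n}u$ therefore decreases in $n$, and its limit $\hat v_\lambda$ is the largest $\lambda$-solution dominated by $u$. Put $\hat w_\lambda\coloneqq\lambda+\hat v_\lambda$.

Clearly $\hat v_0=u$, and $\hat v_\lambda$ decreases in $\lambda$. Since $\psi_\lambda(v)\ge\psi'(\lambda)v$, formula \eqref{eq:FK} gives, for $x\in G_n$,
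\begin{equation}\label{eq:tail}
\hat v_\lambda(x)\le\Big(\max_{\partial G_n}u\Big)\,\E_xe^{-\psi'(\lambda)\tau_n}\xrightarrow[\lambda\to\infty]{}0.
\end{equation}
For an open set $G$, a function $V\ge0$ and a constant $c\ge0$, write
\[
\Phi_G(V,c)(x)\coloneqq\E_x\Big[e^{-\int_0^{\tau_G}V(\xi_t)\dd t}+c\int_0^{\tau_G}e^{-\int_0^sV(\xi_t)\dd t}\dd s\Big].
\]

\begin{lemma}\label{lem:deriv}
For $x\in D$, the map $\ell\mapsto\hat w_\ell(x)$ is non-decreasing and $1$-Lipschitz on $[0,\infty)$. Its right derivative at $\ell>0$ is $\Phi_D(\psi'(\hat w_\ell),\psi'(\ell))(x)$.
\end{lemma}

\begin{proof}
Fix $\ell\ge0$ and $\eps>0$, and put $z_n\coloneqq S^{\ell+\eps}_{G_n}\hat v_\ell$. We have $\hat v_{\ell+\eps}\le z_n\le S_{G_n}^{\ell+\eps}u$, so $z_n\to\hat v_{\ell+\eps}$. Moreover, $z_n\le S_{G_n}^\ell\hat v_\ell=\hat v_\ell$. Thus $\delta_n\coloneqq\eps+z_n-\hat v_\ell$ is at most $\eps$ and converges to $\hat w_{\ell+\eps}-\hat w_\ell$. Subtracting the integral equations for $z_n$ and $\hat v_\ell$ in $G_n$ gives
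\[
\delta_n+\Gs(V_n\delta_n)=\Gs(\eps c_\eps)+\eps,
\]
where
\[
V_n\coloneqq\int_0^1\psi'(\hat w_\ell+\theta\delta_n)\dd\theta,\qquad c_\eps\coloneqq\frac{\psi(\ell+\eps)-\psi(\ell)}{\eps}.
\]
By \eqref{eq:FK}, $\delta_n=\eps\,\Phi_{G_n}(V_n,c_\eps)\ge0$. This proves the first statement. It also shows that $\psi'(\hat w_\ell)\le V_n\le\psi'(\hat w_\ell+\eps)$. Letting $n\to\infty$, we obtain
\begin{equation}\label{eq:sandwich}
\Phi_D(\psi'(\hat w_\ell+\eps),c_\eps)\le\frac{\hat w_{\ell+\eps}-\hat w_\ell}{\eps}\le\Phi_D(\psi'(\hat w_\ell),c_\eps).
\end{equation}

Now let $\ell>0$ and $\eps\to0$. Then $c_\eps\to\psi'(\ell)$, and the potentials in \eqref{eq:sandwich} are at least $\psi'(\ell)>0$. By dominated convergence, it suffices to show that, almost surely,
\[
\int_0^s\psi'(\hat w_\ell(\xi_t)+\eps)\dd t\longrightarrow A_s\coloneqq\int_0^s\psi'(\hat w_\ell(\xi_t))\dd t\qquad\text{for all }s\le\tau_D.
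\]
This is clear if $s<\tau_D$, and also if $s=\tau_D$ and $A_{\tau_D}=\infty$. For the remaining case, note that
\[
\Delta\hat v_\ell=\psi_\ell(\hat v_\ell)\le\psi'(\hat w_\ell)\,\hat v_\ell .
\]
Hence $e^{-A_s}\hat v_\ell(\xi_s)$, stopped at any $\tau_n$, is a non-negative supermartingale. By the maximal inequality it is almost surely bounded on $[0,\tau_D)$. On $\{A_{\tau_D}<\infty\}$ we thus have $\tau_D<\infty$, and $\hat w_\ell(\xi_t)$ is bounded on $[0,\tau_D)$. The convergence follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:all}: existence]
Define
\[
q(x,\ell)\coloneqq1-\Phi_D(\psi'(\hat w_\ell),\psi'(\ell))(x).
\]
By Lemma~\ref{lem:deriv} and \eqref{eq:tail}, $q$ is a Borel function with values in $[0,1]$, and $\int_\ell^\infty q(\cdot,t)\dd t=\hat v_\ell$ for all $\ell\ge0$. So $q$ is a profile with $w_\ell=\hat w_\ell$. Since
\[
\int_0^{\tau_D}\psi'(w_\ell(\xi_s))e^{-A_s^\ell}\dd s=1-e^{-A^\ell_{\tau_D}},
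\]
the definition of $q$ says that $q=R_Dq$. Lemma~\ref{lem:rtp} provides an election with mass $\hat v_0=u$ and with $v_\lambda=\hat v_\lambda$. By Lemma~\ref{lem:decided} it is decided at the boundary.
\end{proof}

\subsection{Uniqueness}
\begin{proof}[Proof of Theorem~\ref{thm:all}: uniqueness]
Let $q$ be the profile of an election that is decided at the boundary. By Lemma~\ref{lem:decided}, its mass $u$ is a solution, and $v_\ell$ is an $\ell$-solution dominated by $u$. Fix $\ell>0$ and put $z\coloneqq\hat v_\ell-v_\ell$. Then
\[
0\le z\le u-v_\ell=\int_0^\ell q(\cdot,t)\dd t .
\]
In $G_n$ we have $z+\Gs(Vz)=\Hs z$, where $V$ is a difference quotient of $\psi$ between $w_\ell$ and $\hat w_\ell$. In particular, $V\ge\psi'(w_\ell)\ge\psi'(w_t)$ for $t\le\ell$. We use \eqref{eq:FK}, and then the identity $q=R_Dq$ together with the strong Markov property at $\tau_n$. This gives
\begin{align*}
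z(x)&\le\int_0^\ell\E_x\big[e^{-A^t_{\tau_n}}q(\xi_{\tau_n},t)\big]\dd t\\
&=\int_0^\ell\E_x\Big[\int_{\tau_n}^{\tau_D}\big(\psi'(w_t(\xi_s))-\psi'(t)\big)e^{-A_s^t}\dd s\Big]\dd t .
\end{align*}
The innermost integral is at most $1$ and decreases to $0$ as $n\to\infty$. Hence $v_\ell=\hat v_\ell$. Thus $u$ determines the functions $v_\ell$. These determine $q=R_Dq$, which determines the election by Lemma~\ref{lem:rtp}.
\end{proof}

\section{Singular sets}\label{s6}

In this section we prove Theorem~\ref{thm:max} and Corollary~\ref{cor:rem}. We use the theorem of Keller \cite{Ke57} and Osserman \cite{Os57}: under \eqref{eq:KO}, the supremum $\kappa(\rho)$ of $u(x)$ over all solutions $u$ in $B(x,\rho)$ is finite. Moreover, $\kappa(\rho)$ decreases to $0$ as $\rho\to\infty$. Indeed, the solutions $\lim_{M\to\infty}S_{B(0,\rho)}M$ converge locally boundedly to the constant $\kappa(\infty)$, and the only constant solution is $0$.

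\subsection{Closed targets}
For closed $F$ and $x\in D$, put $h_F(x)\coloneqq\N_x(\Vs_D(F))$.

\begin{lemma}\label{lem:closed}
Let $F$ and $F'$ be closed.
\begin{enumerate}
\item The function $h_F$ is a solution in $D\setminus F$. It satisfies $h_F(x)\le\kappa(\rho)$ if $B(x,\rho)\cap F=\emptyset$, and it tends to $0$ at every point of $\partial D\setminus F$.
\item In $D\setminus(F\cup F')$ we have $h_{F\cup F'}+h_{F\cap F'}\le h_F+h_{F'}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $D_R\coloneqq D\cap B(0,R)$. In the tree stopped in $D_R$, let an individual score if it meets $F$ and has level less than $R$. For $x\in\R^d$, let $h^R_F(x)$ be the $\N_x$-mass of the event that the root wins this game. It is increasing in $F$. A win uses finitely many individuals, so $h_F^R$ increases to $h_F$ in $D$ as $R\to\infty$.

An individual of level at least $R$ never wins this game. So the outcome is unchanged if every individual is stopped when it meets $F$. By Theorem~\ref{thm:dir},
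\[
h^R_F=S_{D_R\setminus F}(R\1_F)\ \text{ in }D_R\setminus F,\qquad h^R_F=R\1_F\ \text{ elsewhere.}
\]

(1) If $B(x,\rho)\cap F=\emptyset$, then $\Vs_D(F)\subset\Vs_{\R^d}(B(x,\rho)^c)$. By the above, the mass of the latter event is a limit of values at $x$ of solutions in $B(x,\rho)$. Hence $h_F(x)\le\kappa(\rho)$. Thus $h_F$ is a locally bounded limit of solutions in $D\setminus F$, and so it is a solution.

Let $y\in\partial D$ with $B(y,2\rho)\cap F=\emptyset$. Apply (S2) to $h^R_F$ in $D\cap B(y,\rho)$ and let $R\to\infty$. For $x$ in this set we obtain
\[
h_F(x)\le\kappa(\rho)\,\Pb_x(\tau_{B(y,\rho)}<\tau_D).
\]
The right-hand side tends to $0$ as $x\to y$, because $y$ is regular.

(2) Put $a\coloneqq h_F^R$, $b\coloneqq h^R_{F'}$, $c\coloneqq h^R_{F\cap F'}$ and $z\coloneqq a+b-c$. Then $c\le a,b\le z$. Since $a+b=c+z$, convexity gives
\[
e\coloneqq\psi(z)+\psi(c)-\psi(a)-\psi(b)\ge0.
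\]
In $G\coloneqq D_R\setminus(F\cup F')$, (S2) yields $z+\Gs\psi(z)=\Gs e+\Hs z$. On $\partial G$ we have $z\ge\max(a,b)\ge R\1_{F\cup F'}$. By (S1), $z\ge h^R_{F\cup F'}$ in $G$. Now let $R\to\infty$.
\end{proof}

\subsection{Compact sets}
\begin{proof}[Proof of Theorem~\ref{thm:max}--(1)]
For $x\in D\setminus K$, the mass $h_{K^n}(x)$ is finite for large $n$, and hence it decreases to $U_K(x)$. By Lemma~\ref{lem:closed}--(1), $U_K$ is a solution in $D\setminus K$ that tends to $0$ on $\partial D\setminus K$.

Let $u$ be another such solution, extended by $0$ to $\partial D\setminus K$. Fix $n$ and $x\in D\setminus K^n$. For $R>|x|$, the function $u$ is continuous on the closure of $G\coloneqq D_R\setminus K^n$. Let $M$ be its maximum there. By (S2) and subadditivity,
\[
u(x)=S_Gu(x)\le S_G(M\1_{K^n})(x)+S_G(M\1_{\partial B(0,R)})(x).
\]
By Theorem~\ref{thm:dir}, the two terms on the right are the masses of events contained in $\Vs_D(K^n)$ and in $\Vs_{\R^d}(B(0,R)^c)$, respectively. Hence $u(x)\le h_{K^n}(x)+\kappa(R-|x|)$. Letting $R\to\infty$ and then $n\to\infty$ gives $u\le U_K$.
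\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:max}--(3)]
Write $D'\coloneqq D\setminus K$. Stopping the individuals when they meet $K$ does not affect the events $\Vs_D(K^n)$. So $\Ws_D(K)$ depends only on the tree stopped in $D'$. Let $q(x,\ell)\coloneqq\mathrm P_{x,\ell}(\Ws_D(K))$, and let $q^*$ be the profile of the election in $D'$ with mass $U_K$.

If the root has level greater than $\lambda$, subtracting $\lambda$ from all levels gives a quorum tree for $\psi_\lambda$, and $\psi_\lambda\ge\psi$ satisfies \eqref{eq:KO}. By part (1), $\int_\lambda^\infty q(\cdot,t)\dd t$ is the largest $\lambda$-solution in $D'$ that tends to $0$ on $\partial D\setminus K$. It is dominated by $U_K$, so it is the largest $\lambda$-solution dominated by $U_K$. By Theorem~\ref{thm:all} it equals $\int_\lambda^\infty q^*(\cdot,t)\dd t$. Consequently, $q(x,\cdot)=q^*(x,\cdot)$ almost everywhere for each $x\in D'$, and $R_{D'}q=q^*$.

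Let $\Ws'$ be the event that the root has a litter, born before it leaves $D'$, in which $K$ wins for the subtrees of a quorum of members. Then $\Ws'\subset\Ws_D(K)$. By Lemma~\ref{lem:one}, $\mathrm P_{x,\ell}(\Ws')=q^*(x,\ell)$. So $\Ws'=\Ws_D(K)$ holds $\N_x$-almost everywhere, for each $x\in D'$. The levels of children have an absolutely continuous intensity. Hence, almost surely under every $\mathrm P_{x,\ell}$, the two events agree for the subtree of every child.

It follows that electing the individuals whose subtrees lie in $\Ws'$ satisfies (E1)--(E3). This election has profile $q^*$, so by Lemma~\ref{lem:rtp} it is the election with mass $U_K$.
\end{proof}

\subsection{Borel sets}
We use Choquet's theorem \cite{Ch54} in the following form. Let $X$ be a locally compact separable metric space. Let $c$ be a finite, increasing function on its compact subsets with $c(\emptyset)=0$. Assume that $c$ is
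\begin{itemize}
\item strongly subadditive: $c(K\cup K')+c(K\cap K')\le c(K)+c(K')$;
\item right-continuous: for each $K$ and $\eps>0$ there is an open $O\supset K$ with $c(K')\le c(K)+\eps$ for all compact $K'\subset O$.
\end{itemize}
Put $c_*(B)\coloneqq\sup\{c(K):K\subset B\text{ compact}\}$. Then $c_*(B)=\inf\{c_*(O):O\supset B\text{ open}\}$ for every Borel set $B$.

\begin{proof}[Proof of Theorem~\ref{thm:max}--(2)]
Take $X\coloneqq\R^d\setminus\{x\}$ and $c(K)\coloneqq U_K(x)$. This function is finite and increasing. It is right-continuous, because $c(K')\le h_{K^n}(x)$ for $K'$ in the interior of $K^n$, and $h_{K^n}(x)\to c(K)$. Strong subadditivity follows from Lemma~\ref{lem:closed}--(2), since $(K\cup K')^n=K^n\cup K'^n$ and $(K\cap K')^n\subset K^n\cap K'^n$.

An open set $O\subset X$ has an increasing sequence of compact subsets that eventually contains each of its compact subsets. So $\Ws_D(O)$ is measurable and has mass $c_*(O)$.

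Let $B$ be Borel and relatively compact in $X$, so that $c_*(B)<\infty$. By Choquet's theorem there are compact sets $K_j\subset B$ and open sets $O_j\supset B$ such that both $c(K_j)$ and $c_*(O_j)$ tend to $c_*(B)$. Then
\[
\bigcup_j\Ws_D(K_j)\subset\Ws_D(B)\subset\bigcap_j\Ws_D(O_j),
\]
and the two outer events have the same finite mass $c_*(B)$. This proves the claim for such $B$. In general, $\Ws_D(B)$ is the increasing union of the events $\Ws_D(B_j)$, where $B_j\coloneqq\{y\in B:1/j\le|y-x|\le j\}$. The claim follows by monotone convergence.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:rem}]
By Baras and Pierre \cite{BP84}, the only solution of $\Delta u=u^p$ in $\R^d\setminus K$ is $0$ if and only if $C_{2,p'}(K)=0$. Together with Theorem~\ref{thm:max}--(1), this gives (1).

Let $D$ be a bounded $C^2$ domain and let $K\subset\partial D$ be compact. The only solution in $D$ that vanishes on $\partial D\setminus K$ is $0$ if and only if $C_{2/p,p'}(K)=0$. For $p\ge(d+1)/(d-1)$ see Marcus and V\'eron \cite{MV01}. For smaller $p$, points have positive capacity and are not removable \cite{GV91}. By the strong maximum principle, a solution in $D$ that vanishes at $x$ vanishes identically. Now (2) follows from Theorem~\ref{thm:max}--(1) and (2), and from the inner regularity of Bessel capacity on Borel sets.
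\end{proof}

\end{document}
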